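\documentclass[11pt,reqno]{amsart}

\usepackage{amssymb}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{example}[theorem]{Example}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{problem}[theorem]{Problem}
\numberwithin{equation}{section}

\newcommand{\C}{\mathbb{C}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\HH}{\mathbb{H}}
\newcommand{\cob}{\mathbf{d}}
\newcommand{\dn}{d^{\nabla}}
\DeclareMathOperator{\Hdim}{dim_{\mathcal H}}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\area}{area}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\dist}{dist}

\begin{document}

\title{Kleinian groups and logarithmic distortion of dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

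\begin{abstract}
We show that a $K$-quasiconformal deformation of a Kleinian group changes the codimension of its conical limit set by a factor of at most $C(1+\log K)^2$, with an absolute constant $C$. The order in $K$ is optimal. In particular, quasi-Fuchsian limit sets stay at codimension $c/\log^2 K$ or more in every genus, whereas general $K$-quasicircles reach codimension of order $1/K$.
\end{abstract}

\maketitle

\section{Introduction}

Let $\Gamma$ be a Kleinian group. By this we mean a discrete torsion-free subgroup of $\mathrm{PSL}_2(\C)$, not necessarily finitely generated. Its {\em critical exponent} is
\[
\delta(\Gamma)=\inf\Big\{ t>0 \colon \sum_{\gamma\in\Gamma} e^{-t\dist(x,\gamma x)}<\infty \Big\}, \qquad x\in\HH^3.
\]
For a non-elementary group this is the Hausdorff dimension of the conical limit set \cite{BJ}, and of the whole limit set $\Lambda(\Gamma)$ if the group is also geometrically finite. A Kleinian group $\Gamma'$ is a {\em $K$-quasiconformal deformation} of $\Gamma$ if $\Gamma'=f\Gamma f^{-1}$ for a $K$-quasiconformal homeomorphism $f$ of the sphere.

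For such a pair of non-elementary groups, Astala's theorem \cite{astala} gives
\begin{equation}\label{eq:astala}
\frac1K\left(\frac1{\delta(\Gamma)}-\frac12\right)\leqslant \frac1{\delta(\Gamma')}-\frac12\leqslant K\left(\frac1{\delta(\Gamma)}-\frac12\right).
\end{equation}
Near dimension two, this allows the codimension $2-\delta$ to change by a factor of order $K$, and for general sets the estimate is sharp. Within the quasi-Fuchsian space of one closed surface the codimension decays far more slowly \cite{brock}. However, the bounds known there degenerate as the genus grows, which leaves the following question.

\begin{problem}\label{prob}
If no restriction is placed on the topology of $\HH^3/\Gamma$, by how much can a $K$-quasiconformal deformation change $2-\delta$? In particular, do Kleinian groups realise the order $K$ allowed by \eqref{eq:astala}?
\end{problem}

We show that the correct order is $\log^2K$.

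\begin{theorem}\label{thm:main}
There is an absolute constant $C$ such that, for every Kleinian group $\Gamma$ and every $K$-quasiconformal deformation $\Gamma'$ of it,
\begin{equation}\label{eq:main}
\frac{2-\delta(\Gamma)}{C(1+\log K)^2}\leqslant 2-\delta(\Gamma')\leqslant C(1+\log K)^2\,\big(2-\delta(\Gamma)\big).
\end{equation}
The factor $(1+\log K)^2$ cannot be replaced by one of smaller order as $K\to\infty$.
\end{theorem}

By Selberg's lemma the theorem extends to finitely generated groups with torsion. It concerns large distortion: we do not compute $C$, and for $K$ close to $1$ it adds nothing to \eqref{eq:astala}.

We will prove \eqref{eq:main} in its spectral form. With $M=\HH^3/\Gamma$, let
\[
\lambda_0(\Gamma)=\inf\Big\{\int_M|du|^2 \colon u\in C_c^\infty(M),\ \int_M u^2=1\Big\}.
\]
By Sullivan's theorem \cite{sullivan}, $\lambda_0=\delta(2-\delta)$ if $\delta\geqslant1$, and $\lambda_0=1$ otherwise. Hence
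\begin{equation}\label{eq:sullivan}
\lambda_0\leqslant1,\qquad \tfrac12\lambda_0\leqslant 2-\delta\leqslant 2\lambda_0 .
\end{equation}

The proof starts by embedding $f$ in a holomorphic motion. This induces a path of hyperbolic metrics on $M$, of duration $\frac12\log K$, and we have to carry a test function from one end of the path to the other. If the function is kept fixed, its energy may grow exponentially in time, that is, like a power of $K$. Instead, we write its square as a superposition of small tetrahedra and keep these tetrahedra geodesic while the metric changes. Two facts then limit the growth of energy. A geodesic triangle has area at most $\pi$, however far it is stretched. Moreover, the strain obeys a Hardy inequality, so a function of small energy has little mass where the stretching takes place.

The closest earlier estimates go through the volume of the convex core. Burger and Canary \cite{BC} bound $\lambda_0$ from below by the inverse square of the volume of a unit neighbourhood of the core. Brock \cite{brock} combined this with his comparison of volume and Weil--Petersson distance. For deformations of a closed Fuchsian surface group of genus $g$, the volume bounds of \cite{schlenker,KM,BB2} lead in the same way to
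\[
2-\delta\geqslant \frac{c}{g^2(1+\log K)^2}.
\]
To our knowledge, no bound better than a power of $K$ was available uniformly in the topology.

The tools we use have a long history. Straightening and smearing of simplices are due to Gromov and Thurston \cite[Chapter 6]{thurston}. The Hardy inequality comes from the integration by parts of Hodgson and Kerckhoff \cite{HK}, which also underlies the inflexibility theorems of Brock and Bromberg \cite{BB}. On the qualitative side, Kim and Kim \cite{kimkim} relate the bounded volume class to the Cheeger constant, and Farre \cite{farre} shows that quasi-isometric Kleinian surface groups have the same bounded volume class.

\subsection{Quasicircles with and without a group}
Let $D(K)$ be the supremum of $\Hdim f(\R)$ over all $K$-quasiconformal maps $f$ of the sphere. Let $D_F(K)$ be the same supremum restricted to maps which conjugate some cocompact Fuchsian group to a Kleinian group. Smirnov \cite{smirnov} proved that $D(K)\leqslant 1+k^2$ with $k=\frac{K-1}{K+1}$. In the infinitesimal version of this extremal problem, Astala, Ivrii, Per\"al\"a and Prause \cite{aipp} found that Fuchsian groups fall short of the optimum by a constant factor. For large distortion, the two problems differ in order of magnitude.

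\begin{corollary}\label{cor:qf}
For $K\geqslant2$ we have, with absolute implied constants,
\[
2-D_F(K)\asymp\frac1{\log^2K},\qquad\text{while}\qquad 2-D(K)\asymp\frac1K .
\]
\end{corollary}

The second relation is included for comparison. It follows from Smirnov's bound and a classical construction, see Section \ref{se:examples}.

\section{Harmonic deformations}\label{se:deformations}

Throughout, $C$ and $c$ are positive absolute constants whose values may change from line to line. In Sections \ref{se:deformations}--\ref{se:proof} we fix $\Gamma$, $\Gamma'$ and $K$ as in Theorem \ref{thm:main} and set
\[
M=\HH^3/\Gamma,\qquad T=\tfrac12\log K,\qquad L=1+T.
\]
Let $X$ be the universal cover of $M$. Objects on $M$ are identified with $\Gamma$-invariant objects on $X$. We regard a symmetric $2$-tensor as a $1$-form with values in the tangent bundle, and write $\dn$ for the covariant exterior derivative.

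The following is Reimann's theorem \cite{reimann}, in the form given in \cite[Appendix B]{mcmullen} and \cite[Section 5]{BB}.

\begin{proposition}\label{prop:reimann}
There are diffeomorphisms $F_s\colon X\to\HH^3$, $0\leqslant s\leqslant T$, continuously differentiable in $s$ together with all their space derivatives, with the following properties. The pull-backs $g_s$ of the hyperbolic metric descend to $M$, the metric $g_0$ is the given one, and $(M,g_T)$ is isometric to $\HH^3/\Gamma'$. The strain $\eta_s=\frac12\partial_sg_s$ satisfies, with respect to $g_s$,
\begin{equation}\label{eq:harmonic}
\tr\eta_s=0,\qquad (\dn)^*\eta_s=0,\qquad (\dn)^*\dn\eta_s=-\eta_s,\qquad |\eta_s|\leqslant C.
\end{equation}
\end{proposition}

To explain the time scale, let $\mu$ be the Beltrami coefficient of $f$ and let $f_s$ be the normalised solution with coefficient $(\tanh s/\tanh T)\mu$. The vector fields $(\partial_sf_s)\circ f_s^{-1}$ have $\bar\partial$-derivative bounded by $1$, and $F_s$ is the flow of their visual extensions to $\HH^3$.

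Since $\tr\eta_s=0$, all the metrics $g_s$ have the same volume form $dV$. We integrate functions against $dV$, and usually omit it. A subscript $s$ on a norm, a ball or an operator refers to the metric $g_s$. The local size of the strain is measured by the continuous function
\[
W_s(x)=\sup_{B_s(x,1)}\big(|\eta_s|_s+|\nabla\eta_s|_s\big).
\]
By \eqref{eq:harmonic}, $\eta_s$ solves the elliptic system $\big((\dn)^*\dn+\dn(\dn)^*\big)\eta_s=-\eta_s$. Interior estimates in the balls of $(X,g_s)\cong\HH^3$ give
\begin{equation}\label{eq:elliptic}
W_s(x)^2\leqslant C\int_{B_s(x,2)}|\eta_s|_s^2,\qquad\text{and in particular}\qquad W_s\leqslant C.
\end{equation}

\begin{lemma}\label{lemma:hardy}
For every $\varphi\in W^{1,2}(M,g_s)$,
\[
\int_M|\eta_s|_s^2\,\varphi^2\leqslant C\int_M|d\varphi|_s^2 .
\]
\end{lemma}

\begin{proof}
The metric is complete, so we may take $\varphi\in C_c^\infty(M)$. Pair the third equation in \eqref{eq:harmonic} with $\varphi^2\eta_s$ and integrate by parts:
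\[
\int_M\varphi^2|\eta_s|^2=-\int_M\Big(|\varphi\,\dn\eta_s|^2+2\langle\varphi\,\dn\eta_s,\,d\varphi\wedge\eta_s\rangle\Big)\leqslant\int_M|d\varphi\wedge\eta_s|^2 .
\]
It remains to use $|\eta_s|\leqslant C$.
\end{proof}

\subsection{Averaging operators}
Fix one of the metrics $g_s$ and drop the subscript. For a function $\varphi$ on $M$ and $j=0,1,2$, put
\[
A\varphi(x)=\int_{B(x,1)}\varphi,\qquad P^j\varphi(x)=c_*\int_X e^{(j-5)\dist(x,y)}\varphi(y)\,dV(y).
\]
Here $j$ is an index, the integrals are taken in $X$, and $c_*$ is chosen so that $P^01=1$. The same formulas apply to measures. The kernels are symmetric and integrable, as volume in $\HH^3$ grows like $e^{2r}$. Thus the operators are symmetric on $M$ and bounded on $L^1(M)$ by an absolute constant, and $P^0$ preserves the integral over $M$. Also, $P^1A\varphi\leqslant CP^1\varphi$ for $\varphi\geqslant0$.

The next lemma turns a rough density into a test function. We write $|dv|$ for the total variation measure of a function $v$ of bounded variation.

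\begin{lemma}\label{lemma:root}
Let $v$ be a bounded, compactly supported function of bounded variation on $M$. Suppose that
\[
|dv|\leqslant A\big(a\sqrt{|v|}\big)\,dV+\beta
\]
for a non-negative $a\in L^2(M)$ and a finite positive measure $\beta$. Then $\rho=P^0|v|$ satisfies
\[
\int_M|d\sqrt\rho\,|^2\leqslant C\Big(\int_Ma^2+\beta(M)\Big).
\]
\end{lemma}

\begin{proof}
We may assume $v\neq0$, so that $\rho>0$. Differentiating the kernel gives $|d\rho|\leqslant5\rho$.

For a second bound, write $P^0\varphi(x)$ as an integral of $\varphi(\exp_x\xi)$ over $\xi\in T_xX$ against a radial weight. If $x$ moves at unit speed and $\xi$ is parallel along its path, then $\exp_x\xi$ moves at speed at most $\cosh|\xi|\leqslant e^{|\xi|}$. Hence $|dP^0\varphi|\leqslant P^1|d\varphi|$ for smooth $\varphi$, and by approximation for $\varphi$ of bounded variation. We apply this to $\varphi=|v|$, for which $|d\varphi|\leqslant|dv|$. By the Cauchy--Schwarz inequality,
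\[
|d\rho|\leqslant CP^1\big(a\sqrt{|v|}\big)+P^1\beta\leqslant C\sqrt{\rho\,P^2(a^2)}+P^1\beta .
\]
Multiply by $|d\rho|/\rho$ and use $|d\rho|\leqslant 5\rho$ in the last term:
\[
\frac{|d\rho|^2}{\rho}\leqslant C\frac{|d\rho|}{\sqrt\rho}\sqrt{P^2(a^2)}+5P^1\beta .
\]
It follows that $|d\rho|^2/\rho\leqslant CP^2(a^2)+10P^1\beta$, and we integrate over $M$.
\end{proof}

\section{Geodesic simplices in a moving metric}\label{se:simplices}

A {\em $p$-cochain} is a locally bounded Borel function $b$ on $X^{p+1}$. Its coboundary is
\[
\cob b(y_0,\dots,y_{p+1})=\sum_{i=0}^{p+1}(-1)^i\,b(y_0,\dots,\widehat{y_i},\dots,y_{p+1}).
\]
We need one operator from forms to cochains and one in the opposite direction. Both will commute with the orientation-preserving isometries of $(X,g_s)$, and hence preserve $\Gamma$-invariance.

For $y=(y_0,\dots,y_p)$, let $\sigma_s(y)$ be the $g_s$-geodesic simplex with these vertices. To be precise, we take the affine simplex spanned by the points $F_s(y_i)$ in the hyperboloid model, project it radially to $\HH^3$ and apply $F_s^{-1}$. This parametrisation is smooth, and is $C^1$ in $s$, also for degenerate simplices. For a smooth $p$-form $\omega$, set
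\[
I_s\omega(y)=\int_{\sigma_s(y)}\omega .
\]
Stokes' theorem says that $I_sd=\cob I_s$. For a $2$-cochain $b$ we denote its mass on small triangles near $x$ by
\[
[b]_s(x)=\int_{B_s(x,1)^3}|b| .
\]

\begin{lemma}\label{lemma:I}
For a smooth bounded $2$-form $\omega$,
\begin{equation}\label{eq:I}
\|I_s\omega\|_\infty\leqslant\pi\sup|\omega|_s,\qquad [I_s\omega]_s\leqslant CA_s|\omega|_s .
\end{equation}
For a smooth bounded function $\varphi$ on $M$ there are $\Gamma$-invariant $2$-cochains $J_s\varphi$ such that $\partial_sI_s(\varphi\,dV)=\cob J_s\varphi$ and
\begin{equation}\label{eq:J}
\|J_s\varphi\|_\infty\leqslant C\|\varphi\|_\infty,\qquad [J_s\varphi]_s\leqslant C\|\varphi\|_\infty W_s .
\end{equation}
\end{lemma}

\begin{proof}
The first bound in \eqref{eq:I} is the area bound for hyperbolic triangles. For the second, assign to a Borel set $U\subset X$ the integral of $\area_s(\sigma_s(y)\cap U)$ over all triples $y$ of diameter at most $2$. This defines a locally finite measure, invariant under isometries, which is therefore an absolute multiple of $dV$. Integrate the restriction of $|\omega|_s$ to $B_s(x,1)$ against this measure. Since balls are convex, the result dominates $[I_s\omega]_s(x)$.

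The form $\varphi\,dV$ is closed. By Cartan's formula, the derivative of its integral over a moving tetrahedron is the sum of the fluxes through the faces. Thus $\partial_sI_s(\varphi\,dV)=\cob J_s\varphi$, where
\[
J_s\varphi(y_0,y_1,y_2)=\int_{\sigma_s(y_0,y_1,y_2)}\varphi\,n\;d\area_s
\]
and $n$ is the normal velocity of the oriented triangle in $X$. Degenerate triangles contribute zero. Both bounds in \eqref{eq:J} will follow from \eqref{eq:elliptic} and the area bound, once we show that on a non-degenerate triangle $\sigma$
\begin{equation}\label{eq:normal}
|n|\leqslant3\sup_\sigma|\nabla\eta_s|_s .
\end{equation}

We transfer everything to $\HH^3$ by $F_s$. The points of $X$ then move with the velocity field $Y=(\partial_sF_s)\circ F_s^{-1}$, and $\eta=\eta_s$ is the symmetric part of $\nabla Y$. The plane through the three moving vertices can be carried along by a $C^1$ family of isometries. So its normal velocity is $\langle Z,\nu\rangle$, where $Z$ is a Killing field and $\nu$ is the unit normal. Hence $n=\langle Z-Y,\nu\rangle$, and $n$ vanishes at the three vertices.

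Commuting derivatives in curvature $-1$ gives, for orthonormal vectors $e$ and $\nu$,
\[
\langle\nabla^2_{e,e}Y,\nu\rangle-\langle Y,\nu\rangle=2(\nabla_e\eta)(e,\nu)-(\nabla_\nu\eta)(e,e).
\]
The same identity holds for $Z$ with zero on the right. The normal $\nu$ is parallel along the plane. Consequently, along any unit speed geodesic in the plane,
\[
|n''-n|\leqslant3|\nabla\eta| .
\]
By the maximum principle, if \eqref{eq:normal} holds at the ends of a segment in $\sigma$, then it holds on the whole segment. We apply this first to one side of $\sigma$, and then to the segments joining that side to the opposite vertex. This proves \eqref{eq:normal}.
\end{proof}

In the other direction we use the classical map from Alexander--Spanier cochains to forms. Let $\kappa_s(x,y)=\chi(\dist_s(x,y)^2)$, where $\chi\geqslant0$ is smooth, vanishes on $[r^2,\infty)$ for some $r\leqslant1$, and is normalised by $\int_X\kappa_s(x,\cdot)=1$. For a $p$-cochain $b$, define the smooth $p$-form
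\[
R_sb(x)=\frac1{c_0}\int_{X^{p+1}}b(y)\,\kappa_s(x,y_0)\,d_x\kappa_s(x,y_1)\wedge\dots\wedge d_x\kappa_s(x,y_p),
\]
where the integration is in $y$. The constant $c_0$, the same for all $p$ and $s$, is determined by
\begin{equation}\label{eq:normalisation}
R_sI_s\,dV=dV .
\end{equation}
To see that this is possible, note that for $b=I_s\,dV$ the integral is an isometry-invariant $3$-form, hence equal to $c_0\,dV$ for some number $c_0$. In Euclidean space the corresponding number is $1$, as one sees from $b(y)=\frac16\det(y_1-y_0,y_2-y_0,y_3-y_0)$, $\int d_x\kappa\,dy=0$ and $\int y\,d_x\kappa\,dy=dx$. If we rescale a fixed profile and let $r\to0$, then $c_0$ tends to this Euclidean value. We fix $\chi$ once and for all so that $c_0>0$.

\begin{lemma}\label{lemma:R}
We have $R_s\cob=dR_s$. For a bounded $2$-cochain $b$ which does not depend on $s$,
\[
|R_sb|_s\leqslant C[b]_s,\qquad |\partial_sR_sb|_s\leqslant C\|b\|_\infty W_s .
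\]
\end{lemma}

\begin{proof}
Since $\int_Xd_x\kappa_s(x,\cdot)=0$, only the term $i=0$ of $\cob b$ contributes to $R_s\cob b$, and this term gives $dR_sb$. The first bound is immediate from the definition. For the second, let $\gamma\colon[0,1]\to X$ be the $g_s$-geodesic from $x$ to $y$. Then
\[
\partial_s\dist_s(x,y)^2=2\int_0^1\eta_s(\gamma',\gamma')\,dt .
\]
For $y\in B_s(x,1)$, this expression and its differential in $x$ are bounded by $CW_s(x)$. The same is then true of $\partial_s\kappa_s$ and $\partial_sd_x\kappa_s$. The measure of integration does not depend on $s$, and the bound follows.
\end{proof}

\section{Transport of a density}\label{se:transport}

Let $w\in C_c^\infty(M)$. We define its {\em transport} $v_s$ at time $s$ by duality:
\begin{equation}\label{eq:defv}
\int_Mv_s\,\varphi\,dV=\int_Mw\,R_0I_s(\varphi\,dV),\qquad\varphi\in C^\infty(M).
\end{equation}
In words, $w$ is broken into small tetrahedra at time $0$, and these are straightened at time $s$. Explicitly,
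\[
v_s(z)=\int_Xw\,R_0b_{s,z},
\]
where $b_{s,z}(y)=\pm1$ if $z$ is interior to the tetrahedron $\sigma_s(y)$, the sign being its orientation, and $b_{s,z}(y)=0$ otherwise. By \eqref{eq:harmonic} the metrics $g_s$ and $g_0$ are bi-Lipschitz equivalent. So only points at bounded distance from $z$ contribute, and $v_s$ is a bounded function with compact support in $M$. It may change sign.

At time $0$ the transport is a convolution,
\begin{equation}\label{eq:v0}
v_0(z)=\int_{B_0(z,1)}q(z,x)\,w(x)\,dV(x),\qquad |q|\leqslant C,\qquad\int_Xq(z,\cdot)=1 .
\end{equation}
Indeed, the kernel $q$ is invariant under isometries, hence symmetric, and its integral is given by \eqref{eq:normalisation}.

To record how much strain a point has experienced, we introduce
\begin{equation}\label{eq:theta}
\theta_s(x)=\exp\Big(-2\int_0^sW_t(x)\,dt\Big),\qquad N=\int_0^T\!\!\int_MW_s\,\theta_s|dw|_s\;ds .
\end{equation}
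One may think of $\theta_s\,dw$ as the part of the gradient still carried by small triangles. The finite number $N$ bounds the mass of the triangles that have been stretched.

\begin{proposition}\label{prop:transport}
For $0\leqslant s\leqslant T$ the function $v_s$ has bounded variation, and
\begin{equation}\label{eq:crude}
|dv_s|_s(M)\leqslant C\int_M|dw|_0,\qquad\int_M|v_s-v_0|\leqslant CT\int_M|dw|_0 .
\end{equation}
Moreover, there are positive measures $\beta_s$ with $\beta_s(M)\leqslant CN$ such that
\begin{equation}\label{eq:fine}
|dv_s|_s\leqslant CA_s\big(\theta_s|dw|_s\big)\,dV+\beta_s,\qquad\int_M|v_s-v_0|\leqslant CLN .
\end{equation}
\end{proposition}

\begin{proof}
For a bounded $\Gamma$-invariant $2$-cochain $b$, let
\[
\Phi(b)=-\int_Mdw\wedge R_0b=\int_Mw\,R_0\cob b .
\]
The two expressions agree by Lemma \ref{lemma:R} and Stokes' theorem. Let $\omega$ be a $2$-form and $\varphi$ a function on $M$, both smooth and compactly supported. From \eqref{eq:defv} and Lemma \ref{lemma:I} we obtain
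\begin{equation}\label{eq:dual}
\int_Mv_s\,d\omega=\Phi(I_s\omega),\qquad\frac d{ds}\int_Mv_s\,\varphi=\Phi(J_s\varphi).
\end{equation}
Lemma \ref{lemma:R} gives $|\Phi(b)|\leqslant C\|b\|_\infty\int_M|dw|_0$. Together with the first bounds in \eqref{eq:I} and \eqref{eq:J}, this proves \eqref{eq:crude}.

For the finer estimates, we keep $b$ fixed and use the pointwise identity
\[
R_0b=\theta_sR_sb-\int_0^s\partial_t(\theta_tR_tb)\,dt .
\]
By Lemma \ref{lemma:R} and \eqref{eq:theta} we have $|\partial_t(\theta_tR_tb)|_t\leqslant C\|b\|_\infty W_t\,\theta_t$. Now take the wedge product with $dw$. All the metrics have the same volume form, so each term may be estimated in its own metric. This gives
\begin{equation}\label{eq:split}
|\Phi(b)|\leqslant C\int_M\theta_s|dw|_s\,[b]_s+CN\|b\|_\infty,\qquad0\leqslant s\leqslant T.
\end{equation}

First take $b=I_s\omega$. By \eqref{eq:I}, \eqref{eq:dual} and the symmetry of $A_s$,
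\[
\Big|\int_Mv_s\,d\omega\Big|\leqslant\int_MG\,|\omega|_s+CN\sup|\omega|_s,\qquad G=CA_s\big(\theta_s|dw|_s\big).
\]
It follows that $|dv_s|_s(U)\leqslant\int_UG+CN$ for every Borel set $U\subset M$. Thus we may let $\beta_s$ be the positive part of $|dv_s|_s-G\,dV$.

Next take $b=J_s\varphi$ with $|\varphi|\leqslant1$. By \eqref{eq:J}, \eqref{eq:dual} and \eqref{eq:split},
\[
\Big|\frac d{ds}\int_Mv_s\,\varphi\Big|\leqslant C\int_MW_s\,\theta_s|dw|_s+CN .
\]
The integral of the right-hand side over $[0,T]$ is at most $C(1+T)N$. This is the second bound in \eqref{eq:fine}.
\end{proof}

\section{Proof of the distortion bound}\label{se:proof}

The roles of $\Gamma$ and $\Gamma'$ are symmetric. In view of \eqref{eq:sullivan}, both inequalities in \eqref{eq:main} are therefore consequences of the following statement. The optimality claim of Theorem \ref{thm:main} is proved in Example \ref{ex:pA}.

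\begin{theorem}\label{thm:spectral}
If $\Gamma'$ is a $K$-quasiconformal deformation of $\Gamma$, then
\[
\lambda_0(\Gamma')\leqslant C(1+\log K)^2\,\lambda_0(\Gamma).
\]
\end{theorem}

\begin{proof}
Take $u\in C_c^\infty(M)$ with $\int_Mu^2=1$, and let $E=\int_M|du|_0^2$. It suffices to show that $\lambda_0(\Gamma')\leqslant CL^2E$. Let $v_s$ be the transport of $w=u^2$, and put
\[
a_s=\theta_s|du|_s,\qquad\rho_s=P^0_s|v_s| .
\]
Our test function for $\Gamma'$ will be $\sqrt{\rho_T}$. Note that $\theta_s|dw|_s=2|u|a_s$.

Since $\partial_s|du|_s^2\leqslant2W_s|du|_s^2$, the choice of $\theta_s$ gives $\partial_s(a_s^2)\leqslant-2W_sa_s^2$. Hence
\begin{equation}\label{eq:a}
\int_Ma_s^2\leqslant E,\qquad\int_0^T\!\!\int_MW_sa_s^2\;ds\leqslant E .
\end{equation}

We begin by comparing $u^2$ with $v_s$. Insert
\[
u(x)^2-u(z)^2=2u(z)\big(u(x)-u(z)\big)+\big(u(x)-u(z)\big)^2
\]
into \eqref{eq:v0}. By Young's inequality,
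\[
|v_0(z)-u(z)^2|\leqslant\tfrac12u(z)^2+C\int_{B_0(z,1)}\big(u(x)-u(z)\big)^2\,dV(x).
\]
The last term has integral at most $CE$ over $M$. To see this, bound the squared difference by the integral of $|du|_0^2$ along the geodesic from $z$ to $x$, and use that the geodesic flow preserves Liouville measure. We also have $\int_M|dw|_0\leqslant2\sqrt E$. Combining these facts with the two bounds for $v_s-v_0$ in Proposition \ref{prop:transport}, we find that $e_s=(u^2-2|v_s|)_+$ satisfies
\begin{equation}\label{eq:e}
\int_Me_s\leqslant CE+CL\min\{\sqrt E,N\}.
\end{equation}
By the definition of $e_s$,
\begin{equation}\label{eq:ua}
|u|\,a_s\leqslant a_s\sqrt{2|v_s|}+a_s\sqrt{e_s}.
\end{equation}

Next we bound the energy at time $s$ in terms of $N$. From \eqref{eq:fine} and \eqref{eq:ua},
\[
|dv_s|_s\leqslant A_s\big(Ca_s\sqrt{|v_s|}\big)\,dV+\Big(CA_s\big(a_s\sqrt{e_s}\big)\,dV+\beta_s\Big).
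\]
By \eqref{eq:a} and \eqref{eq:e}, the measure in the large parentheses has mass at most
\[
C\sqrt{E(E+LN)}+CN\leqslant C(LE+N).
\]
Lemma \ref{lemma:root} now yields
\begin{equation}\label{eq:energy}
\int_M|d\sqrt{\rho_s}\,|_s^2\leqslant C(LE+N),\qquad0\leqslant s\leqslant T.
\end{equation}

Conversely, the Hardy inequality bounds $N$ in terms of these energies. By \eqref{eq:elliptic} we have $W_s^2\leqslant CP^0_s(|\eta_s|_s^2)$. The symmetry of $P^0_s$, Lemma \ref{lemma:hardy} and \eqref{eq:energy} give
\begin{equation}\label{eq:Wv}
\int_MW_s^2\,|v_s|\leqslant C\int_M|\eta_s|_s^2\,\rho_s\leqslant C(LE+N).
\end{equation}
Substitute \eqref{eq:ua} into the definition of $N$ and apply the Cauchy--Schwarz inequality to each of the two terms:
\begin{align*}
N&\leqslant C\int_0^T\Big(\int_Ma_s^2\Big)^{1/2}\Big(\int_MW_s^2|v_s|\Big)^{1/2}ds\\
&\qquad+C\Big(\int_0^T\!\!\int_MW_sa_s^2\;ds\Big)^{1/2}\Big(\int_0^T\!\!\int_MW_se_s\;ds\Big)^{1/2}.
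\end{align*}
Using \eqref{eq:a}, \eqref{eq:e}, \eqref{eq:Wv} and $W_s\leqslant C$, we obtain
\[
N\leqslant CL\sqrt{E(LE+N)}+C\sqrt{EL(E+LN)}\leqslant CL\sqrt{E(LE+N)} .
\]
As $N$ is finite and $L\geqslant1$, this forces $N\leqslant CL^2E$. Returning to \eqref{eq:energy},
\begin{equation}\label{eq:final}
\int_M|d\sqrt{\rho_T}\,|_T^2\leqslant CL^2E .
\end{equation}

It remains to check that enough mass has survived. If $L^2E\leqslant c$ for a small absolute constant $c$, then \eqref{eq:e} gives $\int_Me_T\leqslant CE+CL\sqrt E\leqslant\frac12$. Therefore
\[
\int_M\rho_T=\int_M|v_T|\geqslant\frac12\int_M(u^2-e_T)\geqslant\frac14 .
\]
Since $g_T$ is complete, $\sqrt{\rho_T}\in W^{1,2}(M,g_T)$ is an admissible test function, and \eqref{eq:final} shows that $\lambda_0(\Gamma')\leqslant CL^2E$. If instead $L^2E>c$, the same conclusion follows from $\lambda_0(\Gamma')\leqslant1$.
\end{proof}

\section{Examples: long necks and narrow gaps}\label{se:examples}

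The first example shows that Theorem \ref{thm:main} is optimal already for one fixed surface.

\begin{example}\label{ex:pA}
Fix a marked closed Riemann surface $S$ of genus two and a pseudo-Anosov mapping class $\psi$. Let $\Gamma_n$ be the quasi-Fuchsian group which simultaneously uniformises $S$ and $\psi^nS$. It is a $K_1^n$-quasiconformal deformation of the Fuchsian group $\Gamma_0$, for a fixed $K_1>1$, and $\delta(\Gamma_0)=1$. We claim that
\begin{equation}\label{eq:pA}
2-\delta(\Gamma_n)\leqslant C/n^2 .
\end{equation}

We may assume that $n$ is large. Let $\mathcal C_n$ be the convex core of $M_n=\HH^3/\Gamma_n$, and let $\ell_n$ be the distance between its two boundary components. We use two known facts.

First, $\vol\mathcal C_n$ is bounded above by an affine function of the Weil--Petersson distance between $S$ and $\psi^nS$ \cite{brock}. So $\vol\mathcal C_n\leqslant Cn$.

Second, $\ell_n$ is bounded below by an increasing affine function of the curve complex distance between shortest curves on $S$ and on $\psi^nS$ \cite[Section 7]{BB}. That distance grows linearly in $n$ \cite[Proposition 4.6]{MM}. So $\ell_n\geqslant cn$.

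Let $\tau$ be the distance in $M_n$ to one of the two components of $M_n\setminus\mathcal C_n$, and put $u=\big(\min\{\tau,\ell_n-\tau\}\big)_+$. This function is $1$-Lipschitz and supported in the compact set $\mathcal C_n$, so $\int|du|^2\leqslant Cn$.

By the Margulis lemma, the thin part of $M_n$ is a finite union of disjoint, relatively compact solid tori. The thick part is thus connected and meets both components of $M_n\setminus\mathcal C_n$. It follows that $\tau$ takes every value in $[0,\ell_n]$ on the thick part. For each integer $j\in[\ell_n/4,3\ell_n/4]$, choose a thick point with $\tau=j$. These points are the centres of disjoint embedded balls of a fixed radius, on which $u\geqslant\ell_n/4-1$. Hence $\int u^2\geqslant cn^3$ and $\lambda_0(\Gamma_n)\leqslant C/n^2$. By \eqref{eq:sullivan}, this proves \eqref{eq:pA}.
\end{example}

Without a group, much faster decay is possible. The construction below follows Gehring and V\"ais\"al\"a \cite{GV}.

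\begin{example}\label{ex:squares}
Let $Q=[-1,1]^2\subset\C$ and $0<\varepsilon\leqslant\frac12$. Consider the similarities
\[
S_j(z)=\frac z8+x_j,\qquad S_j^\varepsilon(z)=\frac{1-\varepsilon}2\,z+z_j,\qquad j=1,\dots,4,
\]
where $x_j$ runs through $\pm\frac14,\pm\frac34$ and $z_j$ through $\frac12(\pm1\pm i)$. Each family maps $Q$ to four disjoint squares in its interior.

Fix a piecewise linear homeomorphism $\phi_{1/2}$ of the plane which is the identity outside $Q$ and satisfies $\phi_{1/2}\circ S_j=S_j^{1/2}$ on $Q$. Follow it by the map which, in each quarter of $Q$, dilates $S_j^{1/2}(Q)$ onto $S_j^\varepsilon(Q)$ and compresses the surrounding frame affinely along the rays from $z_j$. This second map is $C$-Lipschitz with Jacobian at least $2\varepsilon$. So the composition $\phi_\varepsilon$ is $C/\varepsilon$-quasiconformal, is the identity outside $Q$, and satisfies $\phi_\varepsilon\circ S_j=S_j^\varepsilon$ on $Q$.

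Now repeat the construction inside each square $S_j(Q)$, and so on. The dilatation does not accumulate, since each modification takes place where the previous map is a similarity. The limit is a $C/\varepsilon$-quasiconformal map $f$. It takes the attractor of $\{S_j\}$, which lies in $\R$, onto the attractor of $\{S_j^\varepsilon\}$. Therefore
\[
\Hdim f(\R)\geqslant\frac{\log4}{\log2-\log(1-\varepsilon)}\geqslant2-4\varepsilon .
\]
\end{example}

\begin{proof}[Proof of Corollary \ref{cor:qf}]
The lower bound for $2-D_F(K)$ is Theorem \ref{thm:main} with $\delta(\Gamma)=1$. The lower bound for $2-D(K)$ is Smirnov's theorem, since $1-k^2\geqslant1/K$. For the upper bounds we may assume that $K$ is large. They follow from Example \ref{ex:pA} with $n=\lfloor\log K/\log K_1\rfloor$ and from Example \ref{ex:squares} with $\varepsilon=C/K$.
\end{proof}

\section{Isoperimetric estimate for deformations}

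The transport of Section \ref{se:transport} also controls the Cheeger constant
\[
h(\Gamma)=\inf_U\frac{\area\partial U}{\vol U}=\inf_w\frac{\int_M|dw|}{\int_Mw}.
\]
Here $U$ ranges over smooth relatively compact domains in $M=\HH^3/\Gamma$, and $w$ over non-zero, non-negative functions in $C_c^\infty(M)$.

\begin{theorem}\label{thm:cheeger}
If $\Gamma'$ is a $K$-quasiconformal deformation of $\Gamma$, then
\[
\frac1{h(\Gamma)}\leqslant C\Big(\frac1{h(\Gamma')}+\log K\Big).
\]
In particular, if $\Gamma$ is a $K$-quasiconformal deformation of any Fuchsian group, then every smooth relatively compact domain $U\subset\HH^3/\Gamma$ satisfies
\begin{equation}\label{eq:iso}
\vol U\leqslant C(1+\log K)\area\partial U .
\end{equation}
\end{theorem}

For a closed surface of genus $g$, the boundary of the convex core has area $8\pi(g-1)$. Applied to the core, \eqref{eq:iso} recovers the linear bound for volume in terms of Teichm\"uller distance from \cite{schlenker,KM,BB2}, without its explicit constant. The additional information is that the same ratio is respected by every subdomain.

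\begin{proof}[Proof of Theorem \ref{thm:cheeger}]
We may assume $h(\Gamma')>0$. Let $v_s$ be the transport of a non-negative $w\in C_c^\infty(M)$. By \eqref{eq:v0} we have $\int_Mv_0=\int_Mw$. The inequality $h(\Gamma')\int_M|v|\leqslant|dv|_T(M)$ extends by approximation to compactly supported functions $v$ of bounded variation. Hence \eqref{eq:crude} gives
\[
\int_Mw\leqslant\int_M|v_T|+\int_M|v_T-v_0|\leqslant C\Big(\frac1{h(\Gamma')}+T\Big)\int_M|dw|_0 ,
\]
which is the first assertion.

Now let $\Gamma'$ be Fuchsian, and let $t$ be the signed distance to its invariant plane. The vector field $(\tanh t)\,\partial_t$ is $\Gamma'$-invariant, has length at most $1$, and has divergence $1+\tanh^2t\geqslant1$. By the divergence theorem $h(\Gamma')\geqslant1$, and \eqref{eq:iso} follows.
\end{proof}

\end{document}
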